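# Strategyproof Location of Many Facilities without Money

Claude

*Autonomous unpublished manuscript*

**Abstract.** Agents report points of a metric space, a mechanism opens facilities, and each agent's cost is her distance to the nearest one. Without payments, strategyproof mechanisms with a constant approximation ratio were known only for two facilities in general metrics and three on the line. We prove three results for arbitrarily many facilities.

1. In every metric space, facility location with a uniform opening cost has a strategyproof 3-approximation.
2. In every metric space, a strategyproof mechanism is within a factor 3 of the optimal $k$-facility cost. It opens $O(k)$ facilities in expectation, with an exponential tail.
3. On the line and on every tree, a strategyproof mechanism that never opens more than $2k-1$ facilities is within a factor $k+1$ of the optimal $k$-facility cost. With $4k-3$ facilities the factor is 2.

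## 1. Introduction

Kanellopoulos, Voudouris and Zhang [12] end their study of truthful two-facility location by asking about randomization, general metric spaces, and more than two facilities. The first two questions have since been largely answered for their model [11]. We address the third, in the classical nearest-facility model of Procaccia and Tennenholtz [17], where it is a long-standing problem. This model has no approval preferences and no restriction to candidate locations.

### The model

There are $n$ agents with private locations $x_1,\dots,x_n$ in a metric space $(X,d)$. A mechanism maps their reports to a random finite nonempty set $F\subseteq X$. The cost of agent $i$ is $d(x_i,F)$. The mechanism is *strategyproof* (in expectation) if no agent can lower her expected cost by changing her report, whatever the others report. Write

$$\mathrm{SC}(F)=\sum_i d(x_i,F),\qquad \mathrm{OPT}_k=\inf_{|O|\le k}\mathrm{SC}(O).$$

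There are two standard objectives. In *$k$-facility location* the benchmark is $\mathrm{OPT}_k$. In *facility location with opening cost $f$*, the number of facilities is unrestricted and the objective is $f|F|+\mathrm{SC}(F)$.

### Best previous results

**Opening costs.** Fotakis and Tzamos [5] gave an $O(\log n)$-approximation on the line. In general metrics they obtained the ratio 8, but only in the *winner-imposing* model. There, a selected agent is forced to use the facility at her report even if another facility is closer. To our knowledge, no constant ratio was known without this power, even on the line.

**Two facilities.** Lu, Sun, Wang and Zhu [13] obtained the ratio 4 in every metric space and asked about three or more facilities. The ratio was recently improved to $11/3$ in Ptolemaic spaces by Ma and Peng [14], and to about $3.519$ on the line by Jia [9].

**Three facilities on the line.** Aziz, Mackenzie and Suzuki [1] obtained the ratio 8, and Jia [9] obtained 6. Both papers show that their mechanisms are manipulable for every $k\ge4$.

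**General $k$.** On the line, the best known ratio is $n$, by the Equal Cost mechanism [7]. Deterministic anonymous mechanisms have unbounded ratio for $k\ge3$ [6]. Other positive results need restrictions such as $n=k+1$ [4, 7] or the winner-imposing model, where the ratio is $4k$ [5]. For unrestricted instances, we know of no earlier guarantee independent of $n$ for $k\ge4$ on the line or $k\ge3$ in general metrics, even with extra facilities allowed.

### New results

All three theorems use the standard cost $d(x_i,F)$ and exact strategyproofness.

**Theorem 1.** *For every metric space and every $f>0$, there is a strategyproof mechanism with*

$$\mathbb E\big[f|F|+\mathrm{SC}(F)\big]\le 3\inf_O\big(f|O|+\mathrm{SC}(O)\big).$$

**Theorem 2.** *For every metric space and every integer $p\ge3$, there is a strategyproof mechanism such that, on every profile:*

- *(a) $\mathbb E\,\mathrm{SC}(F)\le\big(2+\frac{k}{p-k-1}\big)\mathrm{OPT}_k$ for all $1\le k\le p-2$;*
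- *(b) $\mathbb E|F|\le 3p$;*
- *(c) $\Pr[\,|F|\ge 8p+j\,]\le(5/6)^j$ for all $j\ge0$.*

Taking $p=2k+1$ gives the factor 3 with at most $6k+3$ facilities in expectation.

By a *tree* we mean a finite tree with positive edge lengths, including all points on its edges. Unbounded edges are allowed, so the real line is a tree.

**Theorem 3.** *For every tree and every integer $m\ge1$, there is a strategyproof mechanism that always opens at most $2m-1$ facilities and satisfies*

$$\mathbb E\,\mathrm{SC}(F)\le\frac{m+1}{m+1-k}\,\mathrm{OPT}_k\qquad\text{for all }1\le k\le m.$$

Taking $m=k$ gives the factor $k+1$, and $m=2k-1$ gives the factor 2.

**Scope.** Theorem 1 involves no relaxation. Theorems 2 and 3 are bicriteria results: the mechanism opens more facilities than the benchmark. We do not settle whether exactly $k\ge4$ facilities suffice for a ratio independent of $n$.

### Ideas and credit

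Sequential sampling is manipulable because a selected liar changes who is selected after her. For Theorems 1 and 2 we select the minimal elements of a random partial order. Transitivity then guarantees that adding an agent never causes another agent to be selected.

The order is that of the Johnson–Mehl growth model [10] and is related to the exponential-shift clustering of Miller, Peng and Xu [16]. Opening probabilities roughly proportional to distance come from Meyerson [15] and from [5, 13]. Setting a common scale by a threshold computed from the reports is in the spirit of Equal Cost [7].

For Theorem 3 we start from Jia's manipulable Product-Gap distribution [9], a form of volume sampling [1, 3]. Jia analyzes its cost using random cuts between the selected agents. We also open facilities at the cuts. This makes each agent's expected cost exactly a ratio of determinants, and strategyproofness then follows from negative association.

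## 2. The clock mechanism

Give the agents independent exponential *clocks* $U_1,\dots,U_n$ of mean 1. We ignore the null event that two clocks coincide. Write $d_{ij}$ for the distance between the reports of agents $i$ and $j$.

Given a *price* $\lambda\ge0$, say that $j$ *dominates* $i$ if

$$U_j<U_i\qquad\text{and}\qquad d_{ij}\le\lambda\,(U_i-U_j).$$

The undominated agents are the *winners*. Denote their set by $S$. **The mechanism opens a facility at the report of every winner.** Winners have distinct reports, so $|F|=|S|$.

For Theorem 1 the price is the constant $\lambda=2f$. For Theorem 2 it is the *packing price*

$$\Lambda=\max_{|Q|=p}\ \min_{i\ne j\in Q}\ \frac{d_{ij}}{U_i+U_j}, \tag{1}$$

where $Q$ ranges over sets of agents, and $\Lambda=0$ if $n<p$. The first mechanism takes $O(n^2)$ operations and the second takes $n^{O(p)}$.

Domination persists when the price increases. It is transitive by the triangle inequality, so every loser is dominated by a winner. In particular, the report $x_a$ of any agent $a$ is within $\lambda U_a$ of a facility. Hence

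$$d(z,F)\le\lambda U_a+d(z,x_a)\qquad\text{for every }z\in X\text{ and every agent }a. \tag{2}$$

The case $n=1$ is trivial, so assume $n\ge2$.

**Lemma 4.** *Use either price rule. Let $\lambda^-$ and $S^-$ be the price and the set of winners after agent $i$ is deleted, with the other clocks unchanged. Then:*

- *(a) $S\subseteq S^-\cup\{i\}$;*
- *(b) if $i\notin S$, then $\lambda=\lambda^-$ and $S=S^-$;*
- *(c) $i\in S$ if and only if nobody dominates $i$ at the price $\lambda^-$.*

*Proof.* Under either rule $\lambda\ge\lambda^-$. An agent who is dominated without $i$ is therefore still dominated with $i$. This proves (a).

For (b), let $j$ dominate $i$ at the price $\lambda$, and suppose that $\lambda>\lambda^-$. Then we are using the packing price, $\lambda>0$, and a maximizer $Q$ in (1) contains $i$. Since $d_{ij}\le\lambda(U_i-U_j)<\lambda(U_i+U_j)$, we have $j\notin Q$. For each $l\in Q\setminus\{i\}$,

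$$d_{jl}\ge d_{il}-d_{ij}\ge\lambda(U_i+U_l)-\lambda(U_i-U_j)=\lambda(U_j+U_l).$$

Replacing $i$ by $j$ in $Q$ shows that $\lambda^-\ge\lambda$, a contradiction. So $\lambda=\lambda^-$. Everyone dominated by $i$ is also dominated by $j$, and hence $S=S^-$.

For (c), domination at $\lambda^-$ implies domination at $\lambda$. The converse follows from (b). ∎

Define

$$\theta_i(y)=\min_{j\ne i}\Big(U_j+\frac{d(y,x_j)}{\lambda^-}\Big),$$

with the conventions $0/0=0$ and $a/0=\infty$ for $a>0$. The function $\theta_i$ depends only on the reports and clocks of the other agents. By Lemma 4(c),

$$\text{agent } i\text{, reporting }y\text{, wins if and only if }U_i<\theta_i(y). \tag{3}$$

**Proposition 5.** *Under either price rule, the clock mechanism is strategyproof.*

*Proof.* Fix an agent $i$ with true location $x$ and alternative report $y$. Condition on all the other clocks.

Suppose first that $\lambda^-=0$. Then $S^-$ contains an agent at every location reported by the others. If $i$ is truthful, either she wins, or she is dominated by an agent at $x$ and $S=S^-$. Her cost is zero in both cases.

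Now let $\lambda^->0$. Let $r$ be the distance from $x$ to the nearest report in $S^-$, and put $t=d(x,y)$. Let $\pi(z)=1-e^{-\theta_i(z)}$ be her probability of winning when she reports $z$.

By Lemma 4(b), her truthful expected cost is $r-r\pi(x)$. If she reports $y$, her cost is $r$ when she loses. By Lemma 4(a), it is at least $\min(r,t)$ when she wins. So the lie cannot help if $t\ge r$.

If $t<r$, her expected cost is at least $r-(r-t)\pi(y)$. Applying (2) without agent $i$ gives $r\le\lambda^-\theta_i(x)$. Therefore

$$\theta_i(y)\le\theta_i(x)+\frac{t}{\lambda^-}\le\Big(1+\frac tr\Big)\theta_i(x).$$

The function $1-e^{-u}$ is increasing, concave and zero at $0$, so $\pi(y)\le(1+t/r)\pi(x)$. Thus

$$(r-t)\pi(y)\le\frac{r^2-t^2}{r}\,\pi(x)\le r\pi(x),$$

and the lie does not help. ∎

## 3. The cost of the clock mechanism

Fix a set $O$ of at most $k$ points. Put $\delta_i=d(x_i,O)$ and $D=\sum_i\delta_i=\mathrm{SC}(O)$. Partition the agents into at most $k$ nonempty clusters by assigning each to a nearest point of $O$. Let $a(i)$ be the agent with the smallest clock in the cluster of $i$, and define

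$$Y=\sum_i d_{i,a(i)},\qquad W=\sum_i U_{a(i)}.$$

In a cluster $C$, the agent with the smallest clock is uniformly distributed, and her clock has mean $1/|C|$. Also $d_{i,a(i)}\le\delta_i+\delta_{a(i)}$. Together with (2), this gives

$$\mathrm{SC}(F)\le\lambda W+Y,\qquad \mathbb EW\le k,\qquad \mathbb EY\le 2D. \tag{4}$$

**Proof of Theorem 1.** Take $k=|O|$. Condition on which agent has the smallest clock in each cluster. For $i\ne a(i)$, the difference $U_i-U_{a(i)}$ is exponential with mean 1. Agent $i$ can win only if this difference is less than $d_{i,a(i)}/\lambda$, which has probability at most $d_{i,a(i)}/\lambda$. Hence $\mathbb E|F|\le k+2D/\lambda$. With $\lambda=2f$, (4) gives

$$\mathbb E\big[f|F|+\mathrm{SC}(F)\big]\le(fk+D)+(2fk+2D)=3(fk+D).$$

Take the infimum over $O$. Strategyproofness is Proposition 5. ∎

**Proof of Theorem 2(a).** Put $q=p-k\ge2$. Suppose $\Lambda>0$, and let $Q$ be a maximizer in (1).

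Two members $i,j$ of $Q$ in the same cluster cannot satisfy both $\delta_i<\Lambda U_i$ and $\delta_j<\Lambda U_j$, since that would give $d_{ij}<\Lambda(U_i+U_j)$. So at least $q$ agents satisfy $U_i/\delta_i\le1/\Lambda$. Consequently $\Lambda\le1/T$, where $T$ is the $q$-th smallest of the numbers $U_i/\delta_i\in(0,\infty]$. In particular, $\Lambda=0$ if $D=0$.

The numbers $U_i/\delta_i$ are independent exponentials with rates $\delta_i$. By memorylessness, each successive spacing between their order statistics is, given the past, exponential with rate at most $D$. So for $D>0$, the variable $T$ stochastically dominates a Gamma variable with shape $q$ and rate $D$. The reciprocal of that variable has mean $D/(q-1)$. Hence

$$\mathbb E\Lambda\le \frac{D}{q-1}.$$

Harris's inequality states that a coordinatewise nonincreasing function and a coordinatewise nondecreasing function of independent variables are nonpositively correlated. Here $\Lambda$ is nonincreasing and $W$ is nondecreasing in every clock. Thus $\mathbb E[\Lambda W]\le kD/(q-1)$. Substitute this into (4) and take the infimum over $O$. ∎

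## 4. The number of facilities at the packing price

**Proof of Theorem 2(b).** Write $\theta_i=\theta_i(x_i)$. Call agent $i$ *early* if $U_i<\theta_i/3$. By (3) and the inequality $1-e^{-\theta}\le3(1-e^{-\theta/3})$,

$$\Pr[i\text{ wins}]\le3\Pr[i\text{ is early}].$$

It suffices to show that there are never more than $p$ early agents.

Suppose $Q$ is a set of $p+1$ early agents. They are winners, so their locations are distinct. Choose a pair $i,j\in Q$ that minimizes $\rho=d_{ij}/(U_i+U_j)>0$, labeled so that $U_j<U_i$. The set $Q\setminus\{i\}$ shows that the price without $i$ is at least $\rho$. Therefore

$$3U_i<\theta_i\le U_j+d_{ij}/\rho=U_i+2U_j<3U_i,$$

a contradiction. ∎

**Proof of Theorem 2(c).** If there are fewer than $p$ distinct reports, then $|S|<p$. Otherwise $\Lambda>0$ always, and we define

$$A=\sum_{i=1}^n\ \min_{1\le j\le n}\big(U_j+d_{ij}/\Lambda\big).$$

Each minimum is attained at a winner, and it equals $U_i$ when $i$ is a winner. We will prove

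$$\mathbb E\,(6/5)^{|S|}=\mathbb E\,e^{A/6}\le4^p. \tag{5}$$

Since $(6/5)^8>4$, Markov's inequality then gives (c).

For a set $Q$ of agents, let $U_Q$ be their clocks and let $\Lambda_Q$ be the packing price computed from $Q$ alone. It is homogeneous of degree $-1$ in $U_Q$.

*The equality in (5).* By Lemma 4, we may delete losers one at a time without changing the price or the winners. We may likewise add agents who are dominated at the current price. So $S=Q$ forces $\Lambda_Q=\Lambda>0$, and $S=Q$ holds exactly when both of the following hold:

- All members of $Q$ win when only $Q$ is present. This says that $U_Q$ lies in a set $\Omega_Q$ that is invariant under positive scaling.
- Each $i\notin Q$ satisfies $U_i\ge\min_{j\in Q}(U_j+d_{ij}/\Lambda_Q)$.

On this event, $A$ is the sum of the clocks in $Q$ and of these thresholds. Write it as $A_Q(U_Q)$; this function is homogeneous of degree 1. Integrating out the clocks outside $Q$ leaves the density $e^{-A_Q(u)}$ on $\Omega_Q$. Rescaling $u$ gives

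$$\mathbb E\big[e^{A/6};\,S=Q\big]=\int_{\Omega_Q}e^{-5A_Q(u)/6}\,du=(6/5)^{|Q|}\Pr[S=Q].$$

Summing over $Q$ proves the equality.

*The inequality in (5).* Scan the agents in increasing clock order. Accept $i$ if $d_{ij}>\Lambda(U_i+U_j)$ for every previously accepted $j$. By (1), fewer than $p$ agents are accepted. Let $G$ be the union of the accepted set and the first maximizer of (1) in a fixed ordering of the $p$-sets. Then $|G|\le2p$.

Scaling all clocks by a common factor does not change $G$. Neither does increasing clocks outside $G$: the price and the first maximizer stay the same, and each rejected agent is still blocked by the same accepted agent.

Fix $Q$ with $\Pr[G=Q]>0$. On the event $G=Q$ we have $\Lambda=\Lambda_Q$. Define the following functions of $U_Q$:

$$b_i=\min_{j\in Q}\max\big(U_j,\ d_{ij}/\Lambda_Q-U_j\big)\quad(i\notin Q),\qquad B=\sum_{j\in Q}U_j+\sum_{i\notin Q}b_i.$$

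On this event $b_i\le U_i$, because $i$ was rejected. The index $j$ attaining the minimum in $b_i$ satisfies $U_j+d_{ij}/\Lambda\le3b_i$. Hence $A\le3B$.

Consider the map

$$U_j\mapsto U_j/2\quad(j\in Q),\qquad U_i\mapsto U_i-b_i/2\quad(i\notin Q).$$

It is injective, multiplies Lebesgue measure by $2^{-|Q|}$, and lowers the sum of the clocks by $B/2$. On the event $G=Q$ we have $U_i-b_i/2\ge U_i/2$. So the map halves all clocks and then increases some clocks outside $Q$. It therefore sends this event into itself, up to a null set. Since the clocks have density $e^{-\sum_i U_i}$,

$$\Pr[G=Q]\ge2^{-|Q|}\,\mathbb E\big[e^{B/2};\,G=Q\big]\ge4^{-p}\,\mathbb E\big[e^{A/6};\,G=Q\big].$$

Summing over $Q$ proves (5). Together with Proposition 5, this completes the proof of Theorem 2. ∎

## 5. A worst-case budget on the line and on trees

### 5.1 The mechanism

On the line, the mechanism is as follows. Choose $m$ agents with probability proportional to the product of the $m-1$ gaps between their consecutive reports. Open a facility at each chosen report. Then open one more facility at a uniformly random point of each gap.

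To extend this to a tree $X$, let $A$ be a list of $r\ge1$ points. A *separator* of $A$ is a set $C$ of $r-1$ interior points of edges, disjoint from $A$, such that each of the $r$ components of $X\setminus C$ contains exactly one entry of $A$.

Let $w(A)$ be the $(r-1)$-dimensional volume of the set of separators, with $w(A)=1$ when $r=1$. This volume is finite, because separators lie in the subtree spanned by $A$. It is zero if $A$ has a repeated point. On the line it is the product of the gaps. We write $A+x$ for the list with $x$ appended, and we identify a set of agents with the list of their reports.

**Separator mechanism.** If there are fewer than $m$ distinct reports, open a facility at each of them. Otherwise:

1. Choose a set $A$ of $m$ agents with probability proportional to $w(A)$.
2. Choose a uniformly random separator $C$ of $A$.
3. Open facilities at the $2m-1$ points of $A\cup C$.

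For $m=1$ this is random dictatorship.

### 5.2 Three lemmas

**Lemma 6.** *If the points of $A$ are distinct, then $w(A)>0$. For a uniformly random separator $C$ of $A$ and every $x\in X$,*

$$R(x,A):=\mathbb E\,d(x,A\cup C)=\frac{w(A+x)}{w(A)}.$$

*Proof.* We show that $w(A+x)=\int d(x,A\cup C)\,dC$, where the integral is over separators of $A$. Positivity of $w$ then follows by induction on the number of points. Both sides vanish if $x\in A$, so let $x\notin A$.

Let $C'$ be a separator of $A+x$. Outside a null set, it has a unique point $c$ nearest to $x$. This point lies on the boundary of the component of $x$. Removing $c$ from $C'$ merges that component with the component of some $a\in A$. So $C=C'\setminus\{c\}$ is a separator of $A$, the point $c$ lies on the path from $x$ to $a$, and $d(x,c)<d(x,A\cup C)$.

Conversely, let $C$ be a separator of $A$ with $x\notin C$, and let $a$ be the point of $A$ in the component of $x$. Take any non-vertex point $c$ on the path from $x$ to $a$ with $0<d(x,c)<d(x,A\cup C)$. Then $C\cup\{c\}$ is a separator of $A+x$, and $c$ is its point nearest to $x$.

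These two operations are mutually inverse. For each $C$, the admissible points $c$ have total length $d(x,A\cup C)$. Fubini's theorem finishes the proof. ∎

Fix a root $o\in X$. Let $\varphi(x)\in L^2(X)$ be the indicator function of the path from $o$ to $x$. Then $\|\varphi(x)-\varphi(y)\|^2=d(x,y)$.

**Lemma 7.** *For $A=(a_1,\dots,a_r)$, the weight $w(A)$ is the Gram determinant of the vectors $g_j=\varphi(a_j)-\varphi(a_1)$, $2\le j\le r$. Consequently $w$ is continuous, and $R(x,A)$ is the squared distance from $\varphi(x)$ to the affine hull of $\varphi(A)$.*

*Proof.* By the integral form of the Cauchy–Binet formula, the Gram determinant is the integral of $\det[g_j(c)]_{j,\,c\in C}^2$ over unordered $(r-1)$-sets $C$. We may ignore sets that contain a vertex or a point of $A$.

If $C$ is not a separator, two entries of $A$ lie in the same component. The matrix then has two equal rows or a zero row.

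If $C$ is a separator, the components form a tree whose edges are the points of $C$. The row of $a_j$ is the signed indicator of the path from $a_1$ to $a_j$ in this tree. Order the components by depth below that of $a_1$, and pair each with the edge to its parent. The matrix becomes triangular with diagonal entries $\pm1$.

So the integrand is the indicator of the separators. The statement about $R$ follows from Lemma 6 and the base-times-height formula for Gram determinants. ∎

In particular, $R(x,A)$ does not increase when $A$ grows.

**Lemma 8.** *For a nonempty finite set $T$, a point $x\notin T$, and any point $y$,*

$$R(y,T)\le R(x,T)+R(y,T+x).$$

*Proof.* Consider functions $h(z)=\alpha+\langle v,\varphi(z)\rangle$ with $\alpha\in\mathbb R$ and $v\in L^2(X)$. These are exactly the functions that are absolutely continuous along paths and whose derivative $h'=v$, taken away from the root, is square integrable. By Lemma 7,

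$$\sqrt{R(z,T)}=\max\big\{|h(z)|:\ h=0\text{ on }T,\ \|h'\|\le1\big\}.$$

Let $h$ attain this maximum for $z=y$. Let $h_1$ be $h$ truncated to the closed interval with endpoints $0$ and $h(x)$, and let $h_2=h-h_1$. Then $h_1$ vanishes on $T$, $h_2$ vanishes on $T+x$, and $|h_1(y)|\le|h_1(x)|$. At almost every point at least one of $h_1',h_2'$ is zero, so $\|h_1'\|^2+\|h_2'\|^2\le1$. By Cauchy–Schwarz,

$$
\begin{aligned}
\sqrt{R(y,T)}&\le|h_1(x)|+|h_2(y)|\\
&\le\|h_1'\|\sqrt{R(x,T)}+\|h_2'\|\sqrt{R(y,T+x)}\\
&\le\sqrt{R(x,T)+R(y,T+x)}.\qquad\blacksquare
\end{aligned}
$$

### 5.3 Strategyproofness

Borcea, Brändén and Liggett [2] prove that determinantal measures given by positive contractions are strongly Rayleigh. They also prove that conditioning on cardinality preserves this property, and that it implies negative association. We use the following consequence.

**Fact 9 [2].** *Let $L$ be a positive definite matrix with more than $m$ rows. Let $J$ be a random $m$-set of indices, chosen with probability proportional to the principal minor $\det L_J$. For every index $y$ and every inclusion-nondecreasing set function $g$,*

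$$\mathbb E\big[g(J\setminus\{y\})\mid y\in J\big]\le\mathbb E\big[g(J)\mid y\notin J\big].$$

**Proposition 10.** *The separator mechanism is strategyproof.*

*Proof.* Random dictatorship is strategyproof, so let $m\ge2$. Fix an agent with true location $x$ and alternative report $y$. If the truthful profile has at most $m$ distinct locations, her truthful cost is zero. So we may assume that the other agents report at least $m$ distinct locations.

Let $A$ range over the $m$-sets, and $T$ over the $(m-1)$-sets, of other agents. Define

$$Z=\sum_A w(A),\qquad H=\sum_A w(A+x),\qquad B_z=\sum_T w(T+z),\qquad K=\sum_T w(T+x+y).$$

Then $Z>0$. By Lemma 6, her expected costs when she reports $x$ and $y$ are, respectively,

$$\frac{H}{Z+B_x}\qquad\text{and}\qquad\frac{H+K}{Z+B_y}.$$

The first is at most the second exactly when $H(B_y-B_x)\le K(Z+B_x)$. We prove the stronger inequality

$$H(B_y-B_x)\le KZ. \tag{6}$$

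Both sides of (6) are continuous in the points. We may therefore assume that $x$, $y$ and the other reports are all distinct.

Choose an $m$-subset $J$ of the other reports together with $y$, with probability proportional to $w(J+x)$. By Lemma 7, these weights are the principal minors of the Gram matrix of the vectors $\varphi(z)-\varphi(x)$. This matrix is positive definite by Lemma 6.

Put $g(I)=1/R(x,I)$ for nonempty $I$, and $g(\varnothing)=0$. This function is nondecreasing. Lemma 6 gives

$$\mathbb E\big[g(J)\mid y\notin J\big]=\frac1H\sum_A\frac{w(A+x)}{R(x,A)}=\frac ZH.$$

Lemma 6 also gives $w(T+x+y)=w(T)\,R(x,T)\,R(y,T+x)$. Using Lemma 8,

$$
\begin{aligned}
\mathbb E\big[g(J\setminus\{y\})\mid y\in J\big]
&=\frac1K\sum_T w(T)\,R(y,T+x)\\
&\ge\frac1K\sum_T w(T)\big(R(y,T)-R(x,T)\big)=\frac{B_y-B_x}{K}.
\end{aligned}
$$

Fact 9 now yields $(B_y-B_x)/K\le Z/H$, which is (6). ∎

### 5.4 Social cost

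This step is the affine version of the volume-sampling bounds of Deshpande, Rademacher, Vempala and Wang [3] and of Guruswami and Sinop [8]. We include the proof.

If there are fewer than $m$ distinct reports, the social cost is zero. Otherwise, let $V_r$ be the sum of $w(A)$ over all $r$-sets of agents. By Lemma 6,

$$\mathbb E\,\mathrm{SC}(F)=\frac1{V_m}\sum_{|A|=m}\sum_i w(A+x_i)=(m+1)\frac{V_{m+1}}{V_m}. \tag{7}$$

Let $M$ be the Gram matrix of the vectors $\varphi(x_i)$ after their mean is subtracted. Then $M\mathbf 1=0$. Let $\sigma_1\ge\dots\ge\sigma_{n-1}\ge0$ be the eigenvalues of $M$ on $\mathbf 1^\perp$, and let $e_r$ be their $r$-th elementary symmetric polynomial.

The matrix $M+s\mathbf 1\mathbf 1^{\mathsf T}$ has eigenvalues $sn,\sigma_1,\dots,\sigma_{n-1}$. So its principal $r\times r$ minors sum to $e_r+sn\,e_{r-1}$. In the minor indexed by $A$, subtract the first row from the other rows and the first column from the other columns. Then $s$ appears only in the top left entry, and its cofactor is $w(A)$ by Lemma 7. Comparing coefficients of $s$ gives

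$$V_r=n\,e_{r-1}.$$

By the Eckart–Young theorem, $\sum_{j\ge k}\sigma_j$ is the least total squared distance from the points $\varphi(x_i)$ to an affine subspace of dimension at most $k-1$. For $|O|\le k$, the affine hull of $\varphi(O)$ is such a subspace. Its squared distance from $\varphi(x_i)$ is at most $d(x_i,O)$. Hence $\sum_{j\ge k}\sigma_j\le\mathrm{OPT}_k$.

Every monomial of $e_m$ contains at least $m+1-k$ indices $j\ge k$. Therefore

$$(m+1-k)\,e_m\le e_{m-1}\sum_{j\ge k}\sigma_j\le e_{m-1}\,\mathrm{OPT}_k.$$

Substituting $V_{m+1}/V_m=e_m/e_{m-1}$ into (7) gives the stated bound. Together with Proposition 10, this proves Theorem 3. ∎

## 6. What remains open

The main remaining question is whether exactly $k$ facilities allow a ratio independent of $n$, for $k\ge4$ on the line and $k\ge3$ in general metrics. By Theorem 3, any impossibility on the line must disappear once the budget is doubled. It is also open whether the budget in Theorem 2 can be made to hold with certainty, and whether Theorem 1 extends to nonuniform opening costs, which would cover restricted candidate locations.
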